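\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cN{\mathcal{N}}
\def\tr{\operatorname{tr}}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}

\begin{document}

\title{On the singular curves of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $k$-dimensional manifold of singularities of mean curvature flow modelled on $\R^k\times S^n$ is real analytic, and that it cannot end at a singularity of the same type. For a mean convex surface in $\R^3$, every connected component of the singular set is therefore a point or a closed analytic curve. The proof starts from a H\"older estimate for collapsing tubes, obtained by the blow-up method of Hein-Tosatti and Chu-Lee.
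\end{abstract}

\maketitle

\section{Introduction}

This paper concerns families of hypersurfaces $M_t\subset\R^k\times\R^{n+1}$, $k,n\geq1$, which move by mean curvature:
\begin{equation}\label{MCF}
(\partial_t\mathbf{x})^\perp=\vec H.
\end{equation}
To pass through singularities, we take $M_t$ to be an integral Brakke flow with entropy at most $\Theta<\infty$. We assume it is unit-regular, that is, smooth near each point of Gaussian density one. Smooth compact flows and the level set flows of closed mean convex hypersurfaces belong to this class. Let $\cS_k$ be the set of space-time points at which a tangent flow is a rotation of the shrinking cylinder $\R^k\times S^n$ with multiplicity one. This set can have dimension $k$: a thin torus of revolution in $\R^3$, the ``marriage ring'', collapses onto a circle.

By the work of White \cite{White2000,White2003,White2015}, all singularities of a mean convex flow are spherical or cylindrical. In $\R^3$ the singular set is expected to consist of finitely many points and curves, see \cite{White2002,CM2016}. For rotationally symmetric flows this goes back to Altschuler-Angenent-Giga \cite{AAG1995}. Without symmetry, Colding-Minicozzi proved that cylindrical tangent flows are unique \cite{CM2015} and that $\cS_k$ lies locally in a $k$-dimensional Lipschitz submanifold \cite{CM2016}. In \cite{CM2018} they showed that the singular set of a mean convex flow is a closed $C^1$ submanifold if the arrival time is $C^2$. Later, Sun-Wang-Xue \cite{SWX2025} proved that, apart from a lower dimensional subset, $\cS_k$ lies locally in a $C^{2,\a}$ submanifold. These are the strongest results known to us. They leave open how regular a curve of singularities must be, and whether it can be an arc with endpoints.

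We answer both questions, in all dimensions. Let $\cS_k^\circ$ be the union of all subsets of $\cS_k$ which are homeomorphic to $\R^k$.

\begin{thm}\label{intro-main}
The set $\cS_k^\circ$ is open and closed in $\cS_k$. Each of its points has a space-time neighborhood in which the singular set is a $k$-dimensional real analytic submanifold of a single time slice, contained in $\cS_k$. In this neighborhood the flow is smooth at earlier times and empty at later times.
\end{thm}

\begin{cor}\label{intro-R3}
Let $M_t$ start from a closed embedded surface in $\R^3$ and have only spherical and cylindrical singularities of multiplicity one, as is the case if $M_0$ is mean convex. Then every connected component of the space-time singular set is either a point or a closed embedded real analytic curve in one time slice. Only finitely many components are curves.
\end{cor}

We do not prove that only finitely many components are points.

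Near $\cS_k^\circ$ the flow is a fibration whose fibers collapse. For collapsing Calabi-Yau metrics and K\"ahler-Ricci flows, Hein-Tosatti \cite{HT2020}, Fong-Lee \cite{FL2021} and Chu-Lee \cite{ChuLee} obtained uniform H\"older estimates by rescaling where a weighted H\"older norm is largest and applying a Liouville theorem to the limit; see also Simon \cite{Simon1997}. In Section \ref{sec-holder} we use this idea for \eqref{MCF}, and combine it with Angenent's parameter trick \cite{Angenent1990} to obtain analyticity. In Section \ref{sec-cont} we rule out endpoints. The only unstable mode of a tube is its radius. We measure the error in the radius by a holomorphic function on a complexified base. This function is exponentially small over the part known to collapse, and hence small beyond it.

\section{Preliminary}

Here we set up the equation and state the tools used later. We write $\tau=-t$ for $t<0$. Real balls are denoted by $B_r$ and balls in $\C^k$ by $\B_r$. We fix $\a\in(0,1)$. Unless stated otherwise, constants $C$ depend only on $n,k,\a$.

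\subsection{Local estimates for mean curvature flow}
We call $(x,y,t_0)\in\R^k\times\R^{n+1}\times\R$ an \emph{$\e$-neck at scale $r$} if, for $t\in[-4,-1]$, the flow $r^{-1}(M_{t_0+r^2t}-(x,y))$ is smooth with multiplicity one in $B_{1/\e}$, and is there a graph over $\R^k\times S^n(\sqrt{2n\tau})$ with $C^5$ norm at most $\e$. The axis is always $\R^k\times\{0\}$.

\begin{thm}[{\cite{CM2015}, \cite[Section 3]{CM2016}}]\label{CM}
Let $X_0\in\cS_k$, and rotate so that its tangent flow has axis $\R^k\times\{0\}$. For every $\e>0$ there are $r_0>0$ and a neighborhood $W$ of $X_0$ such that each point of $\cS_k\cap W$ is an $\e$-neck at all scales $r\leq r_0$.
\end{thm}

The closeness in \cite{CM2016} is stated in $C^1$; local regularity \cite{White2005} improves it to $C^5$.

Suppose that $\e$ is small and that two points $(x,y,t)$, $(x',y',t')$, $t\leq t'$, are $\e$-necks at the scale $\rho=(|x-x'|^2+|y-y'|^2+|t-t'|)^{1/2}$. Comparing the two cylinders at time $t-\rho^2$ gives $|y-y'|\leq C\e\rho$ and $|t-t'|\leq C\e\rho^2$. Hence, as in \cite{CM2016},
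\begin{equation}\label{cone}
|y-y'|\leq C\e|x-x'|,\qquad |t-t'|\leq C\e|x-x'|^2.
\end{equation}

We also need the standard stability of necks over a bounded time.

\begin{prop}\label{stability}
Given $\Lambda\geq4$ and $\delta>0$, there is $K=K(n,k,\Theta,\Lambda,\delta)$ with the following property. Suppose $M_{-1}\cap B_K$ consists of regular points of multiplicity one, and is a graph over $\R^k\times S^n(\sqrt{2n})$ with $C^2$ norm at most $1/K$. Then for $t\in[-\frac12,-\Lambda^{-2}]$, the flow in $B_{10(n+k)}$ is smooth with multiplicity one, and is a graph over the shrinking cylinder with $C^5$ norm at most $\delta$.
\end{prop}

\begin{proof}
Take a limit of counterexamples with $K\to\infty$ \cite{Ilmanen1994}. By pseudolocality \cite[Theorem 1.5, Remarks 1.6]{INS2019}, they remain graphs for a definite time. By avoidance and monotonicity, the limit is supported on the shrinking cylinder and has multiplicity at most one. It is unit-regular, so it does not vanish before time $0$. The convergence is then smooth by \cite{White2005}, a contradiction.
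\end{proof}

\subsection{The equation of a tube}
A \emph{tube} is a hypersurface whose slices $\{x=\text{const}\}$ are strictly convex spheres in $\R^{n+1}$. Let $h(x,\theta,t)$, $\theta\in S^n$, be the support function of the slice, so that the tube is parametrized by $(x,h\theta+\nabla h)$. Here $\nabla$ is the connection of the round metric $g$. We write $D$, or lower indices, for derivatives in $x$.

Put $A=\nabla^2h+hg$. The unit normal is $(-Dh,\theta)/w$ with $w=\sqrt{1+|Dh|^2}$, and the second fundamental form is $(A-D^2h)/w$. The vectors $\partial_i-A^{-1}\nabla h_i$ are orthogonal to the slices and have Gram matrix $\delta_{ij}+h_ih_j$. Thus \eqref{MCF} becomes
\begin{equation}\label{tube}
h_t=\Big(\delta_{ij}-\frac{h_ih_j}{1+|Dh|^2}\Big)\big(h_{ij}-\langle A^{-1}\nabla h_i,\nabla h_j\rangle\big)-\tr A^{-1}.
\end{equation}
Set $u=h-\sqrt{2n\tau}$ and
\begin{equation}
\begin{split}
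Ju&=\big(Du,\ \nabla Du,\ \tau^{1/2}D^2u,\ \tau^{-1/2}(\nabla^2u+ug)\big),\\
\cL u&=\tau^{1/2}\Big(u_t-\Delta_xu-\frac{1}{2n\tau}(\Delta_{S^n}+n)u\Big).
\end{split}
\end{equation}
Then \eqref{tube} reads
\begin{equation}\label{eq-u}
\cL u=\cQ(Ju),
\end{equation}
where $\cQ$ is a rational function, regular near $0$, with $\cQ(q)=O(|q|^2)$. Both $J$ and $\cL$ commute with $D$ and with parabolic rescaling of the hypersurface. Moreover, $\cL u-\tau^{1/2}u_t$ is a linear function of $Ju$.

Let $\Pi_0$, $\Pi_1$, $\Pi_2$ be the projections onto spherical harmonics of degree $0$, $1$ and $\geq2$. We identify first harmonics with vectors in $\R^{n+1}$. The operator $\Delta_{S^n}+n$ is invertible on the range of $\Pi_0+\Pi_2$, so $\tau^{-1/2}Ju$ is not needed to control the center: we have
\begin{equation}\label{perp}
|u-\Pi_1u|\leq C\tau^{1/2}\sup_{S^n}|Ju|.
\end{equation}

For $X=(x,t)$, let $P_X=B_{\sqrt\tau}(x)\times S^n\times[2t,t]$. Let $|q|_X$ be the parabolic $C^\a$ norm of $q(x+\sqrt\tau\,\cdot,\cdot,\tau\,\cdot)$ on $B_1\times S^n\times[-2,-1]$. If $q$ is given only on some time interval, we intersect $P_X$ with that interval. Define
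\begin{equation}
\|q\|_\b=\sup_X\tau^{\b/2}|q|_X.
\end{equation}
When the base point is fixed, $|\cdot|_\a$ and $|\cdot|_{2+\a}$ denote the uniform parabolic H\"older norms in the variables $\theta$ and $s=-\log\tau$. At a fixed time they denote the H\"older norms on $S^n$.

Finally, we record the effect of deforming the base. Let $\chi(x,t)\geq0$ be smooth with compact support in $x$. We call $\chi$ \emph{admissible} if $D\chi$, $\tau^{1/2}D^2\chi$ and $\tau^{1/2}\chi_t$ have $\|\cdot\|_0$ norm at most $C_0$. Here $C_0=C_0(k,\a)$ is fixed so large that the three cutoff functions used below are admissible. For small $a\in\R^k$ let
\begin{equation}
u_a(x,\theta,t)=u(x+a\chi(x,t),\theta,t).
\end{equation}
By the chain rule, $(Du)(x+a\chi)=(I+D\chi\otimes a)^{-1}Du_a$. Applying this twice, we find
\begin{equation}\label{chain}
(Ju)(x+a\chi)=E_aJu_a,\qquad \cL u_a=\cQ_a(Ju_a).
\end{equation}
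The linear map $E_a=I+O(|a|)$ and the function $\cQ_a(q)$ are rational in $a$, $q$ and the three derivatives of $\chi$ above. In particular they make sense for small complex $a$ and $q$. We have $\cQ_a(0)=0$ and $\partial_q\cQ_a=O(|a|+|q|)$. Also $\cQ_a=\cQ$ if $a=0$, and outside the support of $\chi$.

\subsection{A Liouville theorem on the shrinking cylinder}

\begin{lma}\label{LV}
Let $\b\in\{0,\frac12\}$. Suppose $\cL v=0$ and $|Jv|\leq\tau^{-\b/2}$ on $\R^k\times S^n\times(-\infty,0)$. If $\b=0$, suppose also that $D\Pi_1v=0$. Then $v$ is a first harmonic independent of $(x,t)$.
\end{lma}

\begin{proof}
Let $v_\ell(x,t)$ be the coefficient in $v$ of a harmonic of degree $\ell$, and put $\mu_\ell=(\ell(\ell+n-1)-n)/2n$. Then $f=\tau^{-\mu_\ell}v_\ell$ solves the heat equation on $\R^k$. By the maximum principle, a solution which is bounded on compact time intervals and tends to zero uniformly as $t\to-\infty$ is zero.

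If $\ell\geq2$, then $\mu_\ell>\frac12$, and \eqref{perp} gives $f=0$. If $\ell=1$, then $|Df|\leq C\tau^{-\b/2}$. So $Df=0$ in both cases and $f$ is constant. If $\ell=0$, then $\mu_0=-\frac12$ and $|f|\leq C\tau^{1-\b/2}$. Interior estimates give $|D^3f|\leq C\tau^{-(1+\b)/2}$, so $D^3f=0$. Being bounded in $x$, $f$ is constant. Letting $\tau\to0$ shows $f=0$.
\end{proof}

\subsection{Two facts about holomorphic maps}
The first is a version of the analytic implicit function theorem which does not need surjectivity.

\begin{lma}\label{IFT}
Let $\mathcal X,\mathcal Y$ be complex Banach spaces. Let $F(v,a)\in\mathcal Y$ be holomorphic for $\|v\|_{\mathcal X}<\rho$ and $a\in\B_\rho$. Suppose $F(0,0)=0$, $\|F\|\leq C'$ and
\begin{equation}\label{lower}
\|v-v'\|\leq C'\|F(v,a)-F(v',a)\|.
\end{equation}
Suppose that for each real $a\in B_\rho$ there is $v(a)$ with $\|v(a)\|<\rho$ and $F(v(a),a)=0$. Then $v(a)$ extends holomorphically to $\B_{1/C''}$, with $\|v(a)\|\leq C''|a|$, where $C''=C''(C',\rho,k)$.
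\end{lma}

\begin{proof}
By \eqref{lower}, $T=\partial_vF(0,0)$ is bounded below, so it has closed range. Let $p$ be a polynomial of degree at most $j$ with $p(0)=0$ and $F(p(a),a)=O(|a|^{j+1})$. We may start with $j=0$ and $p=0$. For real $a$, \eqref{lower} gives $v(a)-p(a)=O(|a|^{j+1})$, and hence
\[
F(p(a),a)+T(v(a)-p(a))=O(|a|^{j+2}).
\]
So the coefficients of degree $j+1$ of $F(p(a),a)$ lie in the range of $T$, and we can correct $p$ to the next order. This yields a formal solution. Its terms satisfy the same recursive inequalities as in the usual implicit function theorem, so it converges on a ball of controlled radius by Cauchy's method of majorants. By \eqref{lower}, its sum is $v(a)$ for real $a$.
\end{proof}

For $a_0\in(0,1)$ we define the complex domains
\begin{equation}
U_R=\bigcup_{x\in B_R}\B_{a_0(R-|x|)}(x).
\end{equation}
They are the balls of the norm $\inf_{x\in\R^k}(|x|+|z-x|/a_0)$ on $\C^k=\R^{2k}$. Thus $U_R$ is convex, $U_R\cap\R^k=B_R$, and $U_{R-d}+\B_{a_0d}\subset U_R$.

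\begin{lma}\label{small}
Given $a_0$ and $\sigma>0$, there are $c,p>0$ with the following property. Let $f$ be holomorphic on $U_R$ with $|f|\leq1$. Suppose $|f|\leq\eta\leq1$ on $\B_{\sigma R}(x_1)\subset U_R$, where $x_1\in U_{R/2}$. Then $|f|\leq\eta^{c(d/R)^p}$ on $U_{R-d}$ for $0<d\leq R/2$.
\end{lma}

\begin{proof}
Let $z\in U_{R-d}$ and $\lambda\in[0,1]$. The ball of radius $a_0\max(d,\lambda R/2)$ about $(1-\lambda)z+\lambda x_1$ lies in $U_R$. So $x_1$ is joined to $z$ by a chain of $O(\log(R/d))$ overlapping balls, consecutive ones of comparable radii, whose fourfold dilates lie in $U_R$. By Hadamard's three circle theorem on complex lines, the exponent of $\eta$ is multiplied by at least a fixed positive number from each ball to the next.
\end{proof}

\section{$C^\a$ estimate of collapsing tubes}\label{sec-holder}

In this section we consider a tube all of whose fibers collapse at time $0$. We show that it is analytic in the base directions, uniformly up to the singular time.

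\begin{thm}\label{analytic}
There are $c_0,C>0$ with the following property. Let $u$ be a smooth solution of \eqref{eq-u} on $B_r\times S^n\times[-r^2,0)$, with $|Ju|_X\leq\e\leq c_0$ whenever $P_X$ lies in this set. Then for $t\in[-c_0r^2,0)$, $u$ extends holomorphically in $x$ to $\B_{c_0r}$, and
\begin{equation}
|Ju(z,\cdot,\cdot)|_\a\leq C(\e+|z|/r)\quad\text{for }z\in\B_{c_0r}.
\end{equation}
\end{thm}

The proof rests on the following estimate.

\begin{prop}\label{Schauder}
Let $v$ be locally $C^{2+\a}$ on $\R^k\times S^n\times(-\infty,0)$. Whenever the left hand side is finite,
\begin{align}
\|Jv\|_{1/2}&\leq C\|\cL v\|_{1/2},\label{S1}\\
\|Jv\|_0&\leq C\big(\|\cL v\|_0+\sup|D\Pi_1v|\big).\label{S0}
\end{align}
\end{prop}

\begin{proof}
Let $\b=\frac12$ or $\b=0$ respectively. If the estimate fails, there are $v_i$ with $\|Jv_i\|_\b=1$ for which the right hand side tends to zero. Choose $X_i=(x_i,t_i)$ with $\tau_i^{\b/2}|Jv_i|_{X_i}\geq\frac12$. We rescale so that the fiber at $X_i$ has unit size:
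\[
\hat v_i(x,\theta,t)=\tau_i^{(\b-1)/2}\big(v_i(x_i+\sqrt{\tau_i}x,\theta,\tau_it)-\Pi_1v_i(x_i,\theta,t_i)\big).
\]
Constant first harmonics are annihilated by $J$ and $\cL$. Therefore
\begin{equation}\label{blowup}
\|J\hat v_i\|_\b=1,\qquad\|\cL\hat v_i\|_\b\to0,\qquad|J\hat v_i|_{(0,-1)}\geq\tfrac12.
\end{equation}
The first two conditions bound $J\hat v_i$ and $\partial_t\hat v_i$ locally in $C^\a$. By \eqref{perp} and $\Pi_1\hat v_i(0,\cdot,-1)=0$, they also bound $\hat v_i$ locally. So a subsequence converges locally to a solution $\hat v$ as in Lemma \ref{LV}. The lemma and the normalization give $\hat v=0$. The interior Schauder estimate on a neighborhood of $P_{(0,-1)}$ then gives $|J\hat v_i|_{(0,-1)}\to0$, contrary to \eqref{blowup}.
\end{proof}

\begin{rem}
In \cite{HT2020,ChuLee} one distinguishes whether the blow-up scale is smaller than, comparable to, or larger than the fiber. Here the first case is the interior Schauder estimate. The other two are both contained in Lemma \ref{LV}: degrees $\ell\geq2$ belong to the fiber, and degrees $0$ and $1$ survive on the base.
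\end{rem}

\begin{proof}[Proof of Theorem \ref{analytic}]
By scaling we take $r=100$. We first prove a H\"older estimate.

\begin{claim}\label{holder}
$|DJu|_X\leq C\e\tau^{-1/4}$ whenever $P_X\subset B_{20}\times S^n\times[-400,0)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{holder}]
Let $\zeta(x,t)$ be a cutoff function equal to $1$ on $\overline{B_{20}}\times[-400,0]$ and supported in $B_{25}\times(-625,0]$. For a unit vector $e$ and $0<\lambda<1$, let $w=(u(x+\lambda e)-u(x))/\lambda$. By \eqref{eq-u}, $\cL w=\gamma\cdot Jw$ for a coefficient $\gamma$ with $|\gamma|_X\leq C\e$.

The differences $J(\zeta w)-\zeta Jw$ and $\cL(\zeta w)-\zeta\cL w$ are linear in $w$, $\nabla w$ and $\tau^{1/2}Dw$, with bounded coefficients. These three quantities are averages of translates of components of $Ju$. Hence
\[
\|\cL(\zeta w)\|_{1/2}\leq C\e\|J(\zeta w)\|_{1/2}+C\e.
\]
For fixed $\lambda$ the norm $\|J(\zeta w)\|_{1/2}$ is finite. So \eqref{S1} gives $\|J(\zeta w)\|_{1/2}\leq C\e$ when $c_0$ is small. Now let $\lambda\to0$.
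\end{proof}

The norm
\[
\|q\|_*=\|q\|_0+\|Dq\|_{1/2}
\]
satisfies $\|qq'\|_*\leq C\|q\|_*\|q'\|_*$. Fix a cutoff function $\chi$ equal to $1$ on $B_1\times[-1,0]$ and supported in $B_2\times(-4,0]$. Let $\mathcal X$ be the Banach space of complex valued functions $v$ vanishing outside the support of $\chi$, with norm $\|Jv\|_*+\|\cL v\|_*$.

\begin{claim}\label{algebra}
$\|Jv\|_*\leq C\|\cL v\|_*$ for $v\in\mathcal X$.
\end{claim}

\begin{proof}[Proof of Claim \ref{algebra}]
Applying \eqref{S1} to $Dv$ gives $\|DJv\|_{1/2}\leq C\|\cL v\|_*$. It follows that
\[
|\partial_tDv|\leq\tau^{-1/2}\big(|\cL Dv|+C|JDv|\big)\leq C\tau^{-3/4}\|\cL v\|_*.
\]
Integrating from $t=-4$, we get $|Dv|\leq C\|\cL v\|_*$. Now apply \eqref{S0}.
\end{proof}

Let $q$ be $Ju$ multiplied by a cutoff function which is $1$ near the support of $\chi$ and is supported in $B_4\times(-16,0]$. By Claim \ref{holder}, $\|q\|_*\leq C\e$. Define
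\[
F(v,a)=\cL v-\cQ_a(q+Jv)+\cQ(q).
\]
Since $\|\cdot\|_*$ is an algebra norm, $F$ is holomorphic and bounded for $\|v\|_{\mathcal X}<\rho$ and $a\in\B_\rho$, where $\rho$ is a small constant and the target has the norm $\|\cdot\|_*$. Moreover,
\[
\|F(v,a)-F(v',a)-\cL(v-v')\|_*\leq C(\rho+\e)\|J(v-v')\|_*.
\]
For $\rho$ and $\e$ small, Claim \ref{algebra} then gives \eqref{lower}.

For real $a\in B_\rho$, put $v(a)=u_a-u$. By \eqref{chain} and Claim \ref{holder}, $F(v(a),a)=0$ and $\|v(a)\|_{\mathcal X}\leq C\e<\rho$. So Lemma \ref{IFT} applies. For $t\geq-1$ we have
\[
u(a,\theta,t)=u(0,\theta,t)+v(a)(0,\theta,t),
\]
and the same identity holds for $Ju$, because $\chi=1$ near $x=0$. This is the required extension, with the required bound.
\end{proof}

\section{Continuation of the collapse}\label{sec-cont}

We now show that a collapsing tube extends across the boundary of its base.

\begin{thm}\label{continuation}
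There are $R>1$ and $\e_0>0$, depending only on $n,k,\Theta$, with the following property. Let $|x_1|=R/4$. Suppose that the space-time origin, and a point $(x,y(x),0)$ over each $x\in B_{R/4}(x_1)$, are $\e_0$-necks at all scales $r\leq1/\e_0$. Then near the origin the singular set is a real analytic graph $\{(x,\gamma(x),0)\}$ over a neighborhood of $0\in\R^k$. This graph lies in $\cS_k$. Near the origin the flow is smooth for $t<0$ and empty for $t>0$.
\end{thm}

We need two lemmas. The first carries a holomorphic extension forward for a bounded time. We write $C_\Lambda$ for constants which may also depend on $\Lambda$.

\begin{lma}\label{forward}
Given $\Lambda\geq4$, there are $a_0,\delta_0\in(0,1)$ with the following property. Let $I=[t_0,t_0/\Lambda]$ and $\delta\leq\delta_0$. Let $u$ be a smooth solution of \eqref{eq-u} on $B_\rho\times S^n\times I$ with $|Ju|_X\leq\delta$. Let $\chi$ be admissible and supported over $B_{\rho-3\sqrt{\tau_0}}$. Suppose $a\mapsto(u_a-u)(\cdot,t_0)$ extends holomorphically to $\B_{a_0}$, and that $J$ of the extension has scaled $C^\a$ norm at most $\delta$. Then $a\mapsto u_a-u$ extends holomorphically to $\B_{a_0}$ for all $t\in I$, as a function on $\R^k\times S^n\times I$, and $\|J(u_a-u)\|_0\leq C_\Lambda\delta$.
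\end{lma}

\begin{proof}
Scale so that $t_0=-1$. For the Cauchy problem on $\R^k\times S^n\times I$, Schauder theory applied to $v-v(\cdot,-1)$ gives solvability and
\[
\|Jv\|_0\leq C_\Lambda\big(\|\cL v\|_0+\|Jv(\cdot,-1)\|_{C^\a}\big).
\]
Let $q$ be $Ju$ multiplied by a cutoff function which is $1$ on $B_{\rho-3}$ and is supported in $B_{\rho-2}$. Consider
\[
\cL v=\cQ_a(q+Jv)-\cQ(q),\qquad v(\cdot,-1)=(u_a-u)(\cdot,-1).
\]
Recall that $\cQ_a(0)=0$ and $\partial_q\cQ_a=O(|a|+|q|)$. For $a_0,\delta_0$ small, the contraction principle gives a unique solution with $\|Jv\|_0\leq C_\Lambda\delta$, and it is holomorphic in $a\in\B_{a_0}$. For real $a$ it equals $u_a-u$, by \eqref{chain} and uniqueness.
\end{proof}

For fixed $x$, the lemma extends $u(\cdot,t)$ holomorphically to $\B_{a_0\chi(x,t)}(x)$. Two such extensions agree on the intersection of their balls, which is convex and, if nonempty, contains a real open set. The identity \eqref{chain} persists for complex $a$. So the extension satisfies $|Ju|_\a\leq C_\Lambda\delta$, at each fixed time, and also jointly in $(\theta,s)$ if $\chi$ is independent of $t$.

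For the second lemma we view \eqref{eq-u} as an equation on the fibers. Put
\[
b=D\Pi_1u,\qquad\phi=\tau^{-1/2}(u-\Pi_1u),\qquad s=-\log\tau.
\]
Then
\begin{equation}\label{Jb}
Ju=\big(b+\tau^{1/2}D\phi,\ \nabla b+\tau^{1/2}\nabla D\phi,\ \tau^{1/2}Db+\tau D^2\phi,\ \nabla^2\phi+\phi g\big).
\end{equation}
Let $\cN(b,\phi)=\tr(\tau^{1/2}Db+\tau D^2\phi)+\cQ(Ju)$, with $Ju$ given by \eqref{Jb}. Then \eqref{eq-u} implies
\begin{equation}\label{fiber}
b_s=\tau^{1/2}\Pi_1D\cN,\qquad\phi_s=\mathcal A\phi+(\Pi_0+\Pi_2)\cN,
\end{equation}
where $\mathcal A=\frac1{2n}\Delta_{S^n}+1$. The operator $\mathcal A$ equals $1$ on constants. On the range of $\Pi_2$ its eigenvalues are at most $-1/n$, and
\begin{equation}\label{decay}
|e^{s\mathcal A}\Pi_2\phi|_{2+\a}\leq C_1e^{-s/n}|\Pi_2\phi|_{2+\a}.
\end{equation}
At a fixed base point we write $|(b,\phi)|=|b|_\a+|\phi|_{2+\a}$. For a solution, $|(b,\phi)|\leq C|Ju|_\a$.

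The next lemma says that, for a tube which collapses at time $0$, the unstable mode $\Pi_0\phi$ is determined by the other modes up to an exponentially small error.

\begin{lma}\label{slaving}
There are $\e_*,\e_{**},\kappa>0$ with the following property. Let $V\subset\C^k$ be open, $\tau_0=e^{-s_0}$ and $\e\leq\e_{**}$. Let $b_0$ and $\phi_0=\Pi_2\phi_0$ be holomorphic on $V$, with $|b_0|_\a\leq\e$ and $|\phi_0|_{2+\a}\leq\e$. For $i\geq1$, let $V_i$ be the set of points at distance more than $i\sqrt{\tau_0}/\kappa$ from the complement of $V$. Then there is a holomorphic function $m_i:V_i\to\C$ such that:
\begin{enumerate}
\item[(i)] $|m_i|\leq\e/2$;
\item[(ii)] if $(b,\phi)$ is a holomorphic solution of \eqref{fiber} on a ball $\B_r(z_0)\subset V$ for all $s\geq s_0$, with
\[
|(b,\phi)|\leq\e_*,\qquad b(s_0)=b_0,\qquad\Pi_2\phi(s_0)=\phi_0,
\]
then $|\Pi_0\phi(s_0)-m_i|\leq2^{-i}$ on $\B_{r-i\sqrt{\tau_0}/\kappa}(z_0)$.
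\end{enumerate}
\end{lma}

\begin{proof}
For $Y=(b,\phi)$, defined for $s\geq s_0$, define $\mathcal TY=(b',\phi')$ by
\begin{align*}
b'(s)&=b_0+\int_{s_0}^se^{-s'/2}\,\Pi_1D\cN(Y)\,ds',\\
\Pi_2\phi'(s)&=e^{(s-s_0)\mathcal A}\phi_0+\int_{s_0}^se^{(s-s')\mathcal A}\,\Pi_2\cN(Y)\,ds',\\
\Pi_0\phi'(s)&=-\int_s^\infty e^{s-s'}\,\Pi_0\cN(Y)\,ds',\qquad\Pi_1\phi'=0.
\end{align*}
Write $|Y|_V=\sup_V|Y|$. Let $V'$ have distance at least $\sqrt{\tau_0}/\kappa$ from the complement of $V$. By Cauchy's estimate, on passing from $V$ to $V'$ each of the at most three factors $\tau^{1/2}D$ contributes $C\kappa$. So on $V'$, for small $Y$ and $\tilde Y$,
\begin{equation}\label{Nest}
\begin{split}
&|\cN(Y)-\cN(\tilde Y)|_\a+\sqrt{\tau_0}\,|D(\cN(Y)-\cN(\tilde Y))|_\a\\
&\qquad\leq C\big(|Y|_V+|\tilde Y|_V+\kappa\big)|Y-\tilde Y|_V.
\end{split}
\end{equation}
We combine this with \eqref{decay} and the Schauder estimate on $S^n$. For $\e_*<1$ and $\kappa$ small we obtain
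\begin{equation}\label{contract}
|\mathcal TY-\mathcal T\tilde Y|_{V'}\leq\tfrac12|Y-\tilde Y|_V\quad\text{if }|Y|_V,|\tilde Y|_V\leq\e_*.
\end{equation}

Let $Y^0=0$ and $Y^i=(b^i,\phi^i)=\mathcal TY^{i-1}$, which is holomorphic on $V_i$. Since $|\mathcal T0|\leq C\e$, \eqref{contract} gives $|Y^i|_{V_i}\leq2C\e\leq\e_*$ for all $i$. Put $m_i=\Pi_0\phi^i(s_0)$. By \eqref{Nest}, $|m_i|\leq C(\e+\kappa)\e$. This proves (i) if $\e_{**}$ and $\kappa$ are small.

A solution as in (ii) is bounded for all $s\geq s_0$, so it is a fixed point of $\mathcal T$. Applying \eqref{contract} $i$ times on shrinking balls proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuation}]
We fix the constants in the following order.
\begin{enumerate}
\item Choose $\Lambda\geq4$ with $C_1\Lambda^{-1/n}\leq\frac12$. Take $a_0,\delta_0$ from Lemma \ref{forward}, and use this $a_0$ to define the domains $U$.
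\item Choose $\delta$ small in terms of $\Lambda$, then $K$ from Proposition \ref{stability}, then $\e\leq\e_{**}$ small in terms of these.
\item Choose $\sigma\leq a_0/8$ small in terms of $\e_*$. Take $p$ from Lemma \ref{small}, and let $\mu=1/(2p+2)$.
\item Choose $R$ large, and finally $\e_0$ small.
\end{enumerate}
For $j\geq0$ set $t_j=-\tau_j=-\Lambda^{-j}$ and
\[
d_j=R\Big(\frac{\sqrt{\tau_j}}R\Big)^{\mu},\qquad\kappa_j=\frac{\sqrt{\tau_j}}{d_j}=\Big(\frac{\sqrt{\tau_j}}R\Big)^{1-\mu}.
\]
Let $R_0=R$ and $R_{j+1}=R_j-4d_j$. Both $R^{-1}\sum d_j$ and $\sum\kappa_j$ tend to zero as $R\to\infty$. In particular we may assume $R_j>3R/4$ and $\kappa_j\leq\e^2$.

By the hypothesis and \eqref{cone}, the necks over $B_{R/4}(x_1)$ fit together into a tube for $t\in[-R^2/16,0)$. Its function $u$ satisfies $|Ju|_X\leq C\e_0$. By Theorem \ref{analytic} and the choice of $\sigma$, this $u$ extends holomorphically, and
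\begin{equation}\label{seed}
|(b,\phi)|\leq\e_*\quad\text{on }\B_{2\sigma R}(x_1)\subset U_{R/2},\text{ for all }t\in[-1,0).
\end{equation}

We prove the following statement by induction on $j$.

\smallskip
\noindent$(H_j)$ \emph{The set $M_{t_j}\cap(B_{R_j}\times B_{R_j})$ is a regular tube of multiplicity one over $B_{R_j}$. Its function $u(\cdot,t_j)$ extends holomorphically to $U_{R_j}$, and there
\[
|b|_\a\leq\frac\e2+C_\Lambda\sum_{i<j}\kappa_i\leq\e,\qquad|\Pi_2\phi|_{2+\a}\leq\e,\qquad|\Pi_0\phi|\leq\e.
\]}

Since the origin is a neck at all scales, the center $\Pi_1u$ of such a tube has size at most $C\e R+1\leq R/4$. In particular, over $B_{R/4}(x_1)$ this is the same tube as in \eqref{seed}.

To prove $(H_0)$, note that the flow is as close as we like to the shrinking cylinder on any given compact subset of $\{t<0\}$, provided $\e_0$ is small. Let $\psi\geq0$ be a fixed cutoff function equal to $1$ on $B_1\times[-1,0]$ and supported in $B_2\times(-2,0]$. Put $\chi=2R\,\psi(x/2R,t/4R^2)$. This is admissible, and it vanishes for $t\leq-8R^2$. Apply Lemma \ref{forward} on finitely many consecutive time intervals, starting before $-8R^2$ and ending at $-1$. We obtain an extension of $u(\cdot,-1)$ to $U_{2R}$ whose norm tends to zero with $\e_0$. This gives $(H_0)$.

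Now assume $(H_i)$ for all $i\leq j$, and let $I_j=[t_j,t_{j+1}]$. The induction step consists of four claims.

\begin{claim}\label{real}
For $t\in I_j$, the flow in $B_{R_j+5\sqrt{\tau_j}}\times B_{R_j}$ is a regular tube of multiplicity one, and $|Ju|_X\leq C_\Lambda\delta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{real}]
For $j=0$ this holds because $\e_0$ is small. Let $j\geq1$ and $|x|<R_j+10\sqrt{\tau_j}$. We use $(H_{j-1})$, Cauchy's estimate, and $d_{j-1}\gg K\sqrt{\tau_{j-1}}$. They show that the flow at time $t_{j-1}$, centered at $(x,\Pi_1u(x,t_{j-1}))$ and rescaled by $\tau_{j-1}^{-1/2}$, satisfies the hypothesis of Proposition \ref{stability}. This gives the assertion within distance $10(n+k)\sqrt{\tau_{j-1}}$ of these centers. Every other point of the region is the center of a ball of radius $2\sqrt{(n+k)\tau_{j-1}}$ which misses $M_{t_{j-1}}$. By comparison with shrinking spheres, the flow does not reach such a point before time $0$.
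\end{proof}

\begin{claim}\label{complex}
For $t\in I_j$, $u$ extends holomorphically to $U_{R_j-d_j}$, with $|Ju|_\a\leq C_\Lambda\delta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{complex}]
Let $\chi(x)$ be the mollification of $(R_j-d_j/2-|x|)_+$ at scale $\sqrt{\tau_j}$. It is admissible on $I_j$, and
\[
(R_j-d_j-|x|)_+\leq\chi(x)\leq(R_j-d_j/4-|x|)_+.
\]
For $x$ in the support of $\chi$ and $a\in\B_{a_0}$, the point $x+a\chi(x)$ has distance at least $a_0d_j/4\gg\sqrt{\tau_j}$ from the complement of $U_{R_j}$. By $(H_j)$ and Cauchy's estimate, $u_a(\cdot,t_j)$ is holomorphic in $a$, and $Ju_a(\cdot,t_j)$ has scaled $C^\a$ norm at most $C\e$ over the support of $\chi$. Together with Claim \ref{real}, this allows us to apply Lemma \ref{forward}.
\end{proof}

\begin{claim}\label{stable}
On $U_{R_j-2d_j}$ we have $|(b,\phi)|\leq C_\Lambda\e$ for $t\in I_j$, and
\[
|b(t_{j+1})-b(t_j)|_\a\leq C_\Lambda\kappa_j,\qquad|\Pi_2\phi(t_{j+1})|_{2+\a}\leq\e.
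\]
\end{claim}

\begin{proof}[Proof of Claim \ref{stable}]
By analytic continuation, \eqref{fiber} holds on $U_{R_j-d_j}$. Fix $z\in U_{R_j-2d_j}$, and let $\Gamma$ be the norm $|(b,\phi)(z)|$ on $S^n\times I_j$. Claim \ref{complex} gives $\Gamma\leq C_\Lambda\delta$. By Cauchy's estimate, \eqref{Jb} and \eqref{fiber}, at $z$ we have
\[
|\cN|_\a\leq C\Gamma^2+C_\Lambda\kappa_j,\qquad|b-b(t_j)|_\a\leq C_\Lambda\kappa_j.
\]
The Schauder estimate for the initial value problem on $S^n$, together with $(H_j)$, gives
\[
\Gamma\leq C_\Lambda(\e+\Gamma^2+\kappa_j).
\]
Since $\delta$ is small, the quadratic term is absorbed. Thus $\Gamma\leq C_\Lambda\e$ and $|\cN|_\a\leq C_\Lambda\e^2$. By \eqref{decay} and Duhamel's formula,
\[
|\Pi_2\phi(t_{j+1})|_{2+\a}\leq C_1\Lambda^{-1/n}\e+C_\Lambda\e^2\leq\e.\qedhere
\]
\end{proof}

It remains to control the unstable mode. This is where \eqref{seed} is used.

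\begin{claim}\label{unstable}
$|\Pi_0\phi(t_{j+1})|\leq\e$ on $U_{R_{j+1}}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{unstable}]
Apply Lemma \ref{slaving} at time $t_{j+1}$ on $V=U_{R_j-2d_j}$, with
\[
b_0=b(t_{j+1}),\qquad\phi_0=\Pi_2\phi(t_{j+1}),\qquad i=\big\lfloor\kappa a_0d_j/\sqrt{\tau_{j+1}}\big\rfloor.
\]
Claim \ref{stable} supplies the hypotheses. The function
\[
f=\Pi_0\phi(t_{j+1})-m_i
\]
is holomorphic on $U_{R_j-3d_j}$, and $|f|\leq C_\Lambda\e\leq1$.

On $\B_{2\sigma R}(x_1)$ we have the solution \eqref{seed}, which exists up to time $0$. By the identity theorem, it agrees at time $t_{j+1}$ with the extension from Claim \ref{complex}. Since $a_0d_j\leq\sigma R$, Lemma \ref{slaving} (ii) gives $|f|\leq2^{-i}$ on $\B_{\sigma R}(x_1)$. By Lemma \ref{small}, on $U_{R_j-4d_j}$ we have
\[
\log|f|\leq-c'\,\frac{d_j}{\sqrt{\tau_j}}\Big(\frac{d_j}R\Big)^p=-c'\Big(\frac R{\sqrt{\tau_j}}\Big)^{1/2}\leq-c'\sqrt R,
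\]
where $c'>0$ is independent of $j$ and $R$. For $R$ large this gives $|f|\leq\e/2$. The claim now follows from Lemma \ref{slaving} (i).
\end{proof}

Claims \ref{real}--\ref{unstable} prove $(H_{j+1})$. Consequently, for all $t\in[-1,0)$ the flow in $B_{R/2}\times B_{R/2}$ is a smooth tube of multiplicity one. Its function $u$ is holomorphic on $U_{3R/4}$, with $Ju$ uniformly bounded. By \eqref{eq-u}, $|u_t|\leq C_\Lambda\tau^{-1/2}$. So $\Pi_1u$ converges uniformly as $t\to0$ to a holomorphic map $\gamma$. By \eqref{perp}, the tube lies within distance $C_\Lambda\sqrt\tau$ of the graph of $\gamma$. Since the origin is a neck at all scales, $\gamma(0)=0$.

Consider a tangent flow at $(x,\gamma(x),0)$, $|x|<R/2$. By Cauchy's estimate $DJu$ is bounded, so the rescaled limit $\hat u$ has $DJ\hat u=0$. This means $\hat u=\langle Px',\theta\rangle+\hat f(\theta,t)$ in the rescaled coordinate $x'$, for a linear map $P$. Hence the tangent flow is smooth with multiplicity one, is invariant under translation along the graph of $P$, and has a compact convex self-shrinking cross section. The cross section is a round sphere by \cite{Huisken1984,GH1986}. Therefore $(x,\gamma(x),0)\in\cS_k$.

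Finally, the area of $M_t\cap(B_{R/2}\times B_{R/2})$ tends to zero as $t\to0$. By Huisken's monotonicity formula, the Gaussian density at points near the origin with $t>0$ is less than one. So the flow is empty there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-main}]
Let $X_0=(x_0,y_0,t_0)\in\cS_k$ lie in the closure of $\cS_k^\circ$. It suffices to show that the conclusion of Theorem \ref{continuation} holds at $X_0$, up to a rigid motion. Indeed, this gives the local description and shows that a neighborhood of $X_0$ in $\cS_k$ lies in $\cS_k^\circ$.

Apply Theorem \ref{CM} with $\e=\e_0/2$, taking $W$ open and small. Let $Z$ be the closure of $\cS_k\cap W$. Every point of $Z$ is an $\e_0$-neck at all scales $r\leq r_0$. By \eqref{cone}, $Z$ is a graph $\{(x,y(x),t(x))\}$ over a compact set $E\subset\R^k$. Again by \eqref{cone}, $t(x)$ has zero derivative on the interior $\Omega$ of $E$, so it is locally constant there. Choose a ball $B$ centered at $x_0$ such that the points of $Z$ over $B$ lie in $W$. By invariance of domain, $\cS_k^\circ\cap W$ projects into $\Omega$. Hence $\Omega\cap B\neq\emptyset$.

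Suppose $x'\in B$ lies on the boundary of an open ball contained in $\Omega$, and let $X'\in Z$ be the point over $x'$. After translating $X'$ to the origin and rescaling, the hypothesis of Theorem \ref{continuation} holds. So $\cS_k\cap W$ contains a graph over a neighborhood of $x'$, and thus $x'\in\Omega$.

If $\Omega$ did not contain $B$, take a point of $\Omega$ close to a point of $B\cap\partial\Omega$. The largest ball in $\Omega$ about it would have a boundary point $x'\in B\setminus\Omega$, which we have just excluded. Therefore $B\subset\Omega$, and the previous paragraph applies to $x'=x_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-R3}]
The singular set is compact, and spherical singularities are isolated in it. So $\cS_1$ is compact. A component with more than one point lies in $\cS_1$, and contains nontrivial connected subsets of arbitrarily small diameter. By Theorem \ref{CM} and \eqref{cone}, such a subset is a graph over an interval. Hence the component meets $\cS_1^\circ$.

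By Theorem \ref{intro-main}, $\cS_1^\circ$ is open and closed in the singular set. It is a compact one-dimensional real analytic manifold on which time is locally constant. Thus it is a finite union of closed analytic curves, each lying in one time slice, and these are exactly the components which are not points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAG1995} S. Altschuler, S. Angenent and Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).

\bibitem{Angenent1990} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{ChuLee} J. Chu and M.-C. Lee, \emph{On the H\"older estimate of K\"ahler-Ricci flow}, arXiv preprint (2021).

\bibitem{CM2015} T. H. Colding and W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem{CM2016} T. H. Colding and W. P. Minicozzi II, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).

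\bibitem{CM2018} T. H. Colding and W. P. Minicozzi II, \emph{Regularity of the level set flow}, Comm. Pure Appl. Math. 71 (2018).

\bibitem{FL2021} F. T.-H. Fong and M.-C. Lee, \emph{Higher-order estimates of long-time solutions to the K\"ahler-Ricci flow}, J. Funct. Anal. 281 (2021).

\bibitem{GH1986} M. Gage and R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986).

\bibitem{HT2020} H.-J. Hein and V. Tosatti, \emph{Higher-order estimates for collapsing Calabi-Yau metrics}, Camb. J. Math. 8 (2020).

\bibitem{Huisken1984} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984).

\bibitem{Ilmanen1994} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem{INS2019} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).

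\bibitem{Simon1997} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem{SWX2025} A. Sun, Z. Wang and J. Xue, \emph{Regularity of cylindrical singular sets of mean curvature flow}, arXiv preprint (2025).

\bibitem{White2000} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem{White2002} B. White, \emph{Evolution of curves and surfaces by mean curvature}, Proceedings of the ICM, Vol. I (Beijing, 2002).

\bibitem{White2003} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\bibitem{White2005} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem{White2015} B. White, \emph{Subsequent singularities in mean-convex mean curvature flow}, Calc. Var. Partial Differential Equations 54 (2015).

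\end{thebibliography}

\end{document}
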